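\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{remark}{Remark}

\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\cH}{\mathcal{H}}

\title{Instanton Floer homology and the entropy of mapping classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A mapping class of a closed surface acts on the compact space of conjugacy classes of representations of the surface group in $\SU(2)$. We show that the topological entropy of this action is at least the logarithm of the stretch factor. So every pseudo-Anosov class has positive entropy there, even if it acts trivially on homology. The proof uses surgery exact triangles to identify the dimension of a generalized eigenspace in instanton Floer homology with a multiple of the geometric intersection number of two curves. As an application, we determine the mapping classes of zero entropy for every non-abelian compact connected Lie group.
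\end{abstract}

\section{Introduction}

For a closed, connected, oriented surface $S$ of genus $g\ge 2$, let
\[
  \X(S)=\Hom(\pi_1S,\SU(2))/\SU(2)
\]
be the character variety. A mapping class $\phi$ of $S$ induces a homeomorphism of this compact space, and we write $h(\phi,\X(S))$ for its topological entropy. The complexity of $\phi$ on the surface itself is measured by its stretch factor $\lambda(\phi)$. If $\phi^k$ preserves each piece of the Nielsen--Thurston decomposition, then $\lambda(\phi)^k$ is the largest dilatation of $\phi^k$ on a pseudo-Anosov piece; if there is no such piece, then $\lambda(\phi)=1$. Our main result compares these two numbers.

\begin{theorem}\label{thm:main}
For every mapping class $\phi$ of a closed oriented surface $S$ of genus at least $2$,
\[
  h(\phi,\X(S))\ \ge\ \log\lambda(\phi).
\]
In particular, every pseudo-Anosov class acts on $\X(S)$ with positive topological entropy.
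\end{theorem}

Goldman proved that the whole mapping class group acts ergodically on $\X(S)$ \cite{Goldman-ergodic}, and his problem list \cite{Goldman-problems} asks about the dynamics of individual elements. For the one-holed torus and the four-holed sphere much is known \cite{Brown,Cantat}. In higher genus, Hadari \cite{Hadari} computed the growth of degrees on complex character varieties, but this gives no lower bound on the compact real locus. There is an elementary lower bound from the abelian and binary dihedral representations, on which the action is governed by the homology of $S$ and its double covers. It gives nothing when these homological actions are trivial. As far as we know, it has been open whether a pseudo-Anosov class can have zero entropy on $\X(S)$.

Our method comes from the paper of Kronheimer and Mrowka on the Alexander polynomial \cite{KM-Alexander}. A surface in a $3$-manifold gives an operator on instanton Floer homology, and Floer's surgery triangle splits along its generalized eigenspaces. Kronheimer and Mrowka used this to obtain a skein relation for the Euler characteristics of the eigenspaces, and so identified them with the coefficients of the Alexander polynomial. (The same identification was obtained by Lim \cite{Lim}.) We apply this idea to dimensions. For non-separating curves $x,y\subset S$, let $B(x,y)$ be the cobordism obtained from a thickening of $S$ by attaching a $2$-handle along $x$ on one side and along $y$ on the other. We insert $B(x,y)$ into a suitable closed manifold and look at the next-to-top eigenspace of the operator associated to $S$. The triangles give inequalities that match the rule for intersection numbers under the flip of a triangulation. They lead to the formula
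\begin{equation}\label{eq:intro}
  \text{dimension of the eigenspace}=d\cdot i(x,y),
\end{equation}
where $i(x,y)$ is the \emph{geometric} intersection number, $x$ and $y$ are not isotopic, and $d>0$ is a constant. (See Theorem~\ref{thm:rank}.) With $x=\phi^n(y)$, the Floer homology grows like $\lambda(\phi)^n$. We then show that it cannot grow faster than the entropy on $\X(S)$ allows.

Both steps have precedents. Formulae like \eqref{eq:intro} go back to Khovanov and Seidel \cite{KS}, and one appears in bordered Heegaard Floer homology \cite{LOT}. In sutured instanton homology, Baldwin, Li and Ye \cite{BLY} bound the dimension from above by a count of intersection points; it is the lower bound that we need. For the twisted character variety, which is smooth, Smith \cite{Smith} related Floer homology to curves on the surface in genus $2$, and Daemi and Scaduto \cite{DS} used instanton homology in every genus to prove that the action is faithful up to symplectic isotopy. The passage from Floer homology to volume growth, and then to entropy by Yomdin's theorem, is familiar in symplectic dynamics \cite{FS}. The integral-geometric form of it that we use is taken from \c{C}ineli, Ginzburg and G\"urel \cite{CGG}. What is new here is the lower bound in \eqref{eq:intro}, for bundles that may be trivial on $S$, and its application to the singular space $\X(S)$.

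\medskip
Section~\ref{sec:background} collects the facts we need about instanton homology and entropy. The formula \eqref{eq:intro} is proved in section~\ref{sec:eigenspace}, and the main theorem in section~\ref{sec:volume}. Section~\ref{sec:applications} contains some applications, among them the following extension to other groups.

\begin{corollary}\label{cor:G}
Let $G$ be a non-abelian compact connected Lie group, and let $\X(S,G)=\Hom(\pi_1S,G)/G$. Then
\[
  \log\lambda(\phi)\ \le\ h(\phi,\X(S,G))\ \le\ 2g\,(\dim G)\log\lambda(\phi).
\]
Thus the entropy is zero if and only if some power of $\phi$ is a product of Dehn twists about disjoint curves.
\end{corollary}

\section{Background}\label{sec:background}

\subsection{Instanton Floer homology}

Let $Y$ be a closed, connected, oriented $3$-manifold, and let $\omega\subset Y$ be a closed $1$-manifold that has odd intersection with some closed oriented surface. We refer to $\omega$ as a \emph{cycle}. We write $I_*(Y)_\omega$ for the instanton Floer homology, with complex coefficients, of a $U(2)$ bundle whose determinant is dual to $\omega$. The conventions are those of \cite{KM-sutures}. Up to isomorphism, the group depends only on the class of $\omega$ in $H_1(Y;\Z/2)$. The critical points of the Chern--Simons functional are the conjugacy classes of representations $\pi_1(Y\setminus\omega)\to\SU(2)$ that send the meridians of $\omega$ to $-1$. We call these \emph{twisted representations}.

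A point and a closed oriented surface $F\subset Y$ give operators $\mu(\mathrm{pt})$ and $\mu(F)$ on $I_*(Y)_\omega$. All these operators commute, and $\mu(F)$ depends linearly on the homology class of $F$.

\begin{definition}
A \emph{marked manifold} is a triple $(Y,\omega,F)$ in which $F\subset Y$ is a closed oriented surface, every component of $F$ has genus at least $2$, and $\omega\cdot F$ is odd. We write $J(Y)$ for the simultaneous generalized eigenspace of $(\mu(\mathrm{pt}),\mu(F))$ with eigenvalues $(2,-\chi(F))$, and $j(Y)$ for its dimension.
\end{definition}

The space $J(Y)$ is unchanged if $F$ is replaced by a homologous surface with the same Euler characteristic. We quote two results from \cite{KM-sutures}.

\begin{itemize}
\item If $F$ is connected and has positive genus, then the eigenvalues of $\mu(F)$ on the generalized $2$-eigenspace of $\mu(\mathrm{pt})$ are even integers of absolute value at most $-\chi(F)$. This holds whatever the parity of $\omega\cdot F$. See \cite[Proposition~7.5]{KM-sutures} and \cite[section~2.1]{KM-Alexander}.
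\item If $(Y,\omega,F)$ is marked, $Y$ is irreducible, and $F$ is connected and of minimal genus in its homology class, then $J(Y)\ne0$. See \cite[Theorem~7.21]{KM-sutures}.
\end{itemize}

\begin{lemma}\label{lem:compress}
If an essential simple closed curve on $F$ bounds a disk whose interior is disjoint from $F$, then $J(Y)=0$.
\end{lemma}

\begin{proof}
Compression gives a homologous surface with no sphere components and Euler characteristic $\chi(F)+2$. Applying the first result above to each of its components, we see that $-\chi(F)$ is not an eigenvalue of $\mu(F)$ on the generalized $2$-eigenspace of $\mu(\mathrm{pt})$.
\end{proof}

\subsection{The surgery triangle}

A \emph{triad} on an oriented torus is an ordered triple of slopes, any two of which meet once. Its \emph{sign} is its cyclic order in the circle of slopes. For a framed knot and $\epsilon=\pm1$, the triads
\begin{equation}\label{eq:triads}
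  (\infty,0,\epsilon),\qquad (0,\epsilon,\infty),\qquad (0,\infty,-\epsilon)
\end{equation}
all have the same sign.

Take a knot in a marked manifold, disjoint from $\omega$ and $F$, and take a triad on the boundary of its exterior. In any one of the three Dehn fillings, add the core of the solid torus to $\omega$. Floer's theorem says that the instanton homology groups of the three fillings then form an exact triangle \cite{BD}, \cite[Theorem~2.1]{Scaduto}. The direction of the arrows is determined by the sign of the triad. Each map is induced by a $2$-handle cobordism, carrying a bundle that is a product away from the knot. The maps therefore commute with $\mu(\mathrm{pt})$ and $\mu(F)$, and, as in \cite{KM-Alexander}, the three spaces $J$ form an exact triangle. We may prescribe the cycle in one of the fillings in advance: move it off the core, and let a different filling carry the added core.

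We shall also use two triangles at once. Take two disjoint knots, with a triad for each, and choose for each knot the slope whose core is to be added. Let $Y_{ab}$, for $a,b\in\{0,1,2\}$, be the filling that uses the $a$-th slope on the first knot and the $b$-th slope on the second.

\begin{lemma}\label{lem:two-knots}
If the two triads have the same sign and $J(Y_{00})=0$, then
\[
  j(Y_{11})+j(Y_{22})\ \ge\ j(Y_{01})+j(Y_{10}).
\]
\end{lemma}

\begin{proof}
Write $J_{ab}$ and $j_{ab}$ for the spaces and their dimensions. By exactness, the maps between $J_{01}$ and $J_{02}$, and between $J_{10}$ and $J_{20}$, are isomorphisms. So the assertion is unaffected by exchanging the labels $1$ and $2$ in both triads, and we may assume that every arrow increases an index by $1$ mod $3$. A map for the first knot commutes up to sign with a map for the second, because the handles can be attached in either order.

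Let $r$ be the rank of $J_{22}\to J_{02}$, so that $J_{02}\to J_{12}$ has rank $j_{01}-r$. The composite $J_{01}\cong J_{02}\to J_{12}$ factors through $J_{11}\to J_{12}$, so the latter has rank at least $j_{01}-r$. Let $s$ be the rank of $J_{10}\to J_{11}$, so that $J_{12}\to J_{10}$ has rank $j_{10}-s$. The composite $J_{12}\to J_{10}\cong J_{20}$ factors through $J_{12}\to J_{22}$, so the latter has rank at least $j_{10}-s$. Exactness at $J_{11}$ and at $J_{22}$ now gives
\[
  j_{11}\ge s+(j_{01}-r),\qquad j_{22}\ge (j_{10}-s)+r .
\]
Adding these proves the lemma.
\end{proof}

\begin{lemma}\label{lem:reglue}
Let $R$ be a component of $F$. The number $j(Y)$ is unchanged if we cut $Y$ along $R$, reglue by an orientation-preserving diffeomorphism, and use any cycle that agrees with $\omega$ outside a collar of $R$.
\end{lemma}

\begin{proof}
Let $K$ be a non-separating curve on a parallel copy of $R$, with the surface framing. The $0$-surgery on $K$ has $J=0$ for any choice of added core, by Lemma~\ref{lem:compress}. If we add the core to the $0$-surgery, the triangle identifies $J$ of $(Y,\omega)$ with $J$ of the $+1$-surgery. If we add it to the $\infty$-surgery, the triangle identifies $J$ of $(Y,\omega\cup K)$ with the same space. The $+1$-surgery is the regluing by a Dehn twist. Such twists generate the mapping class group of $R$, and the curves $K$ generate $H_1(R;\Z/2)$.
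\end{proof}

\subsection{Entropy}

We use three standard results from dynamics.

\begin{enumerate}
\item[(E1)] (Bowen \cite[Theorem~17]{Bowen}.) For a continuous equivariant map $A\to A'$ between compact metric systems, the entropy of $A$ is at most the entropy of $A'$ plus the supremum of the entropies of the fibers. The last term is zero if the fibers are finite, or if they are orbits of a compact Lie group whose action commutes with the dynamics.

\item[(E2)] (Yomdin \cite{Yomdin}; see also \cite{Gromov}.) Let $\Psi$ be a $C^\infty$ diffeomorphism of a compact Riemannian manifold, and let $\Lambda$ be a compact $C^\infty$ submanifold. Write $B(z,n,\varepsilon)$ for the set of points whose orbits stay at distance less than $\varepsilon$ from the orbit of $z$ at times $0,\dots,n$. For every $\eta>0$ there are $\varepsilon>0$ and $C$ such that
\[
  \vol\Psi^n\bigl(\Lambda\cap B(z,n,\varepsilon)\bigr)\le Ce^{\eta n}
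  \qquad\text{for all $z$ and $n$.}
\]

\item[(E3)] (Thurston; see \cite{FLP,Ivanov}.) If a simple closed curve $y$ cannot be isotoped off a pseudo-Anosov piece of $\phi$ of maximal dilatation, then
\[
  \limsup_{n\to\infty}\tfrac1n\log i(\phi^n y,y)=\log\lambda(\phi).
\]
\end{enumerate}

\section{The next-to-top eigenspace}\label{sec:eigenspace}

In this section $S$ has genus at least $3$.

\subsection{Two inequalities}\label{subsec:ineq}

For a non-separating curve $x\subset S$, let $H_x$ be obtained from $S\times[0,1]$ by attaching a $2$-handle along $x\times\{1\}$. It is a cobordism from $S$ to a surface $S_x$ whose genus is one less. The \emph{block}
\[
  B(x,y)=(-H_y)\cup_S H_x
\]
is a cobordism from $S_y$ to $S_x$. It is a product if $i(x,y)=1$. If $x$ and $y$ are disjoint and not isotopic, then $y$ is an essential curve in $S_x$ and bounds a disk in the block.

Let $u$ be a non-separating curve, placed at an interior level of $S\times[0,1]$ with the surface framing. Surgery on $u$ has the following effect on $H_x$, relative to $S\times\{0\}$:
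\begin{equation}\label{eq:surgery}
  \text{$\pm1$-surgery gives } H_{D_u^{\pm1}x},\qquad
  \text{$0$-surgery gives } H_u\cup B(x,u).
\end{equation}
Here $D_u$ is the Dehn twist about $u$, with the handedness that makes the first statement true.

Fix a marked manifold of the form $X\cup H_{x_0}$, in which $S_{x_0}$ is a component of $F$ and any other components lie in $X$. A \emph{realization} of a non-separating curve $x$ is a marked manifold obtained by replacing $H_{x_0}$ with $H_x$. We glue by the identity along $S$ and by any orientation-preserving diffeomorphism along $S_x$, and we allow any cycle that agrees with $\omega$ in $X$. By Lemma~\ref{lem:reglue}, the function $j$ takes finitely many values on the realizations of $x$. Let $f^-(x)$ and $f^+(x)$ be the least and the greatest.

We say that three curves form a \emph{triangle} if they are $x$, $u$ and $D_u^{\pm1}x$, with $i(x,u)=1$. An example is given by the three circles in a theta graph whose regular neighborhood is a one-holed torus.

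\begin{lemma}\label{lem:triangle}
If $p,q,r$ form a triangle, in any order, then
\[
  f^+(p)\le f^+(q)+f^+(r),\qquad f^-(p)\ge f^-(q)-f^+(r).
\]
\end{lemma}

\begin{proof}
By \eqref{eq:surgery}, any realization of $p$ lies in a surgery triangle with some realizations of $q$ and $r$.
\end{proof}

\begin{lemma}\label{lem:ptolemy}
Let $x$ and $v$ be disjoint and not isotopic, let $u$ meet each of them once, and let $u'=(D_xD_v)^{\pm1}u$. Then
\[
  f^-(u')+f^+(u)\ \ge\ f^-(x)+f^-(v).
\]
\end{lemma}

\begin{proof}
Write $u'=(D_xD_v)^{-\epsilon}u$. Place $u$ and $v$ in $H_x$, with $u$ at the higher level. Use the triad $(\infty,0,\epsilon)$ on $u$ and the triad $(0,\infty,-\epsilon)$ on $v$; these have the same sign by \eqref{eq:triads}. The manifold $Y_{00}$ contains $B(x,v)$, so $J(Y_{00})=0$ by Lemma~\ref{lem:compress}. By \eqref{eq:surgery}, the manifolds $Y_{01}$, $Y_{10}$ and $Y_{11}$ realize $x$, $v$ and $u$ respectively. Finally $Y_{22}$ realizes
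\[
  D_v^{-\epsilon}D_u^{\epsilon}x=D_v^{-\epsilon}D_x^{-\epsilon}u=u',
\]
and we can arrange that it is any given realization of $u'$. Now apply Lemma~\ref{lem:two-knots}.
\end{proof}

The hypothesis of this lemma is symmetric in $u$ and $u'$.

\subsection{Arcs}

Suppose now that $S=\Sigma\cup E$, where $\Sigma$ and $E$ meet in their common connected boundary and $E$ has genus at least $3$. A \emph{closure} of a properly embedded arc $a\subset\Sigma$ is the union of $a$ with a non-separating arc in $E$. It is a non-separating curve and is not isotopic into $\Sigma$. Any two closures differ by a diffeomorphism supported in $E$.

A \emph{star} in $\Sigma$ is an embedded graph with one interior vertex and $m$ legs ending on $\partial\Sigma$. We number the legs in their cyclic order at the vertex, and we write $a_{kl}$ for the arc formed by the $k$-th and $l$-th legs.

\begin{lemma}\label{lem:star}
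For $m=3$, the arcs $a_{kl}$ have closures $\gamma_{kl}$ that form a triangle. For $m=4$, they have closures for which $(x,v,u,u')=(\gamma_{12},\gamma_{34},\gamma_{13},\gamma_{24})$ satisfies the hypothesis of Lemma~\ref{lem:ptolemy}.
\end{lemma}

\begin{proof}
There is a star in $E$ with the given endpoints, with any prescribed cyclic order at its vertex, and with connected complement. To see this, attach a thickened star to a collar of $\partial E$, and glue a connected planar surface to all the new boundary circles. The result has genus at most $m-1\le3$, and adding handles turns it into $E$.

Choose the cyclic order so that the two stars form a graph whose $m$ edges have the same cyclic order at both vertices. Let $\gamma_{kl}$ be the circle formed by the $k$-th and $l$-th edges. Any three edges have a one-holed torus as their regular neighborhood. So there is a sign $\epsilon$, depending only on our conventions, such that
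\[
  D_{\gamma_{kl}}^{\epsilon}\gamma_{kp}=\gamma_{lp}
  \qquad\text{whenever $k,l,p$ are in cyclic order.}
\]
This proves the first assertion. For the second, the curves $\gamma_{12}$ and $\gamma_{34}$ can be pulled apart at both vertices. They are not homologous, because the star in $E$ has connected complement. Applying the displayed rule to $(1,2,3)$ and then to $(3,4,2)$ gives $D_{\gamma_{34}}^\epsilon D_{\gamma_{12}}^\epsilon\gamma_{13}=\gamma_{24}$.
\end{proof}

Let $Y$ be a marked manifold in which $F$ has a distinguished component $R$, of genus one less than $S$. We write $Y[x,y]$ for any marked manifold obtained by cutting $Y$ along $R$ and inserting $B(x,y)$. The two gluing maps are arbitrary orientation-preserving diffeomorphisms, the cycle agrees with $\omega$ outside the block, and $S_x$ takes the place of $R$. Let $f^\pm(x,y)$ be the extreme values of $j(Y[x,y])$. By Lemma~\ref{lem:reglue} the gluing along $S_y$ does not matter, so for fixed $y$ these are functions of the kind considered in section~\ref{subsec:ineq}.

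Put $d=j(Y)$. Lemmas~\ref{lem:compress} and~\ref{lem:reglue} give
\begin{equation}\label{eq:base}
  f^\pm(x,y)=d\,i(x,y)\qquad\text{if $i(x,y)\le1$ and $x,y$ are not isotopic.}
\end{equation}
Applying Lemma~\ref{lem:triangle} to a triangle containing $y$, we also have
\begin{equation}\label{eq:parallel}
  f^+(y,y)\le 2d .
\end{equation}
Neither \eqref{eq:base} nor \eqref{eq:parallel} requires the decomposition $S=\Sigma\cup E$.

\begin{proposition}\label{prop:arcs}
Let $y\subset\Sigma$ be a non-separating curve, and let $\hat a$ be a closure of an arc $a\subset\Sigma$. Then $f^\pm(\hat a,y)=d\,i(a,y)$.
\end{proposition}

\begin{proof}
Diffeomorphisms supported in $E$ and a collar of $\partial\Sigma$ fix $y$. So $f^\pm(\hat a,y)$ depends only on the isotopy class of $a$, and we write it as $f^\pm(a)$.

We first show, by induction on $n$, that $f^+(a)\le nd$ if $a$ meets $y$ transversely in $n$ points. For $n\le1$ this is \eqref{eq:base}. For $n\ge2$, the intersection points divide $a$ into two end segments and at least one inner segment. The surface $\Sigma\setminus y$ is connected, so when we cut it along the two end segments, each component meets $\partial\Sigma$. There is therefore a path from $\partial\Sigma$ to an inner segment that is disjoint from $y$ and otherwise disjoint from $a$. Together with $a$ it forms a star with three legs. The other two arcs of this star meet $y$ in $n'$ and $n''$ points, where $n',n''\ge1$ and $n'+n''=n$. Lemmas~\ref{lem:star} and~\ref{lem:triangle} complete the inductive step.

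For the lower bound, regard $\Sigma$ as a once-punctured surface. Every essential arc is an edge of an ideal triangulation, and any two ideal triangulations are related by flips \cite{Hatcher}. There is a triangulation all of whose edges meet $y$ at most once: take two arcs that run parallel to $y$ on either side, triangulate the annulus between them with two more arcs, and extend. The proposition holds for the edges of this triangulation by \eqref{eq:base}.

Suppose that it holds for the edges of some triangulation, and flip an edge $e$ to $e'$. Intersection numbers with $y$ obey the tropical Ptolemy rule: the sum over the two diagonals of the quadrilateral equals the larger of the two sums over opposite sides. So
\[
  i(e,y)+i(e',y)=i(b,y)+i(b',y)
\]
for one pair of opposite sides $b,b'$. Join the center of the quadrilateral to its four corners to form a star. Lemmas~\ref{lem:star} and~\ref{lem:ptolemy} give
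\[
  f^-(e')\ \ge\ f^-(b)+f^-(b')-f^+(e)\ =\ d\,i(e',y).
\]
With the upper bound, this proves the proposition for $e'$.
\end{proof}

\begin{corollary}\label{cor:stable}
Let $x$ and $y$ be transverse non-separating curves in $\Sigma$. Then $f^-(x,y)\ge d\,i(x,y)$. If the component of $\Sigma\setminus(x\cup y)$ containing $\partial\Sigma$ is adjacent to both sides of $x$, then also $f^+(x,y)\le d\,|x\cap y|$.
\end{corollary}

\begin{proof}
Choose an arc $a$ meeting $x$ once, and put $a_N=D_x^Na$. Suitable closures of $a_N$ and $a_{N+1}$ form a triangle with $x$. Hence
\[
  f^-(x,y)\ \ge\ d\bigl(i(a_{N+1},y)-i(a_N,y)\bigr)
\]
for every $N$. The first assertion follows because $i(a_N,y)/N\to i(x,y)$.

For the second, take disjoint paths in $\Sigma\setminus(x\cup y)$ from $\partial\Sigma$ to two distinct points of $x$, arriving on opposite sides. Join them by a non-separating arc in $E$. Together with $x$ we obtain a theta graph whose neighborhood is a one-holed torus. Its other two circles are closures of arcs, and between them they meet $y$ in $|x\cap y|$ points. Apply Lemma~\ref{lem:triangle} and Proposition~\ref{prop:arcs}.
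\end{proof}

\subsection{Caps}

A general pair of curves in $S$ leaves no room for the subsurface $E$. We now restrict to manifolds from which the extra genus can be borrowed.

Fix a closed surface $T$ of genus $4$ and a non-separating curve $c'\subset T$. Let $c$ be an essential curve in a closed connected surface $R$. Form $R\#T$ at a point of $c$ and a point of $c'$. Let $s$ be the circle along which the sum is made, and let $z$ be the curve $c\#c'$, which meets $s$ twice. The \emph{cap} $C(R,c)$ is obtained from $(R\#T)\times[0,1]$ by attaching $2$-handles along $s\times\{0\}$ and $z\times\{1\}$. It is a cobordism from $R\sqcup T$ to the connected surface
\[
  \hat R=(R\setminus c)\cup(T\setminus c'),
\]
and it is a product outside a neighborhood of $c\cup c'$. Note that $\chi(\hat R)=\chi(R)+\chi(T)$.

\begin{definition}
A marked manifold is \emph{capped} if it has the form $C(R,c)\cup N$ with $F=R\cup T$.
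\end{definition}

In a capped manifold we may equally well compute $J$ using $\hat R$. The manifold $Y[x,y]$ is formed by inserting the block along $R$, between the cap and $N$, so it is again capped.

\begin{lemma}\label{lem:cap}
For fixed $N$ and $\omega\cap N$, the number $j(C(R,c)\cup N)$ is independent of the essential curve $c$, of the gluing maps, and of the part of the cycle in the cap.
\end{lemma}

\begin{proof}
Lemma~\ref{lem:reglue} applies to each of $R$, $T$ and $\hat R$, and the first homology of the cap is generated by curves in $R$ and $T$. So the gluing maps and the cycle do not matter. It follows that all non-separating curves $c$ give the same number, say $d$.

Apply section~\ref{subsec:ineq} to the surface $R\#T$, with $F=\hat R$. Let $\Sigma$ and $E$ be the punctured copies of $R$ and $T$. The curves $z$ are the closures of the essential arcs $a\subset\Sigma$. By the previous paragraph, $f^+$ and $f^-$ agree on these closures and depend only on $a$. Call the common value $f(a)$; it equals $d$ if $a$ is non-separating. An arc is non-separating exactly when its class in $H_1(\Sigma,\partial\Sigma;\Z/2)$ is non-zero.

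Let $a$ be essential and separating, so that both sides have positive genus. From the midpoint of $a$ draw one homologically non-trivial leg on each side. This gives a star with $a=a_{13}$ in which $a_{12}$, $a_{34}$ and $a_{24}$ are non-separating. Lemmas~\ref{lem:star} and~\ref{lem:ptolemy} give $f(a)+d\ge 2d$. Alternatively, draw two homologically independent legs on the same side. This gives a star with $a=a_{12}$ in which $a_{34}$, $a_{13}$ and $a_{24}$ are non-separating, and so $2d\ge f(a)+d$.
\end{proof}

\begin{lemma}\label{lem:nonfilling}
Let $Y$ be capped, with $j(Y)=d$. Let $x,y\subset S$ be non-separating curves in minimal position with $i(x,y)>0$, and suppose that a non-separating curve $c$ is disjoint from both. Then $f^-(x,y)\ge d\,i(x,y)$. If the component of $S\setminus(x\cup y)$ containing $c$ is adjacent to both sides of $x$, then also $f^+(x,y)\le d\,i(x,y)$.
\end{lemma}

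\begin{proof}
The curve $c$ is non-separating and is isotopic to neither $x$ nor $y$, so it remains essential in $S_x$ and in $S_y$. By Lemma~\ref{lem:cap}, we may assume that the cap of $Y[x,y]$ is $C(S_x,c)$.

The handles of the cap are attached near $c\cup c'$, away from $x$ and $y$. We can therefore attach them before the handles of the block. The manifold is then the union of $N$, the cap $C(S_y,c)$, and the block $B(x,y)$ formed in the larger surface $\hat S=(S\setminus c)\cup(T\setminus c')$. In other words, it is $Y'[x,y]$, where $Y'=C(S_y,c)\cup N$ is marked by the connected surface at the top of its cap. By Lemma~\ref{lem:cap} again, $j(Y')=d$.

The surface $\hat S$ is the connected sum of $S$ with a surface of genus $3$, made at a point of $c$. The curves $x$ and $y$ remain in minimal position there. Both assertions now follow from Corollary~\ref{cor:stable}.
\end{proof}

\subsection{The dimension formula}

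\begin{theorem}\label{thm:rank}
Let $Y$ be capped, and let $x$ and $y$ be non-isotopic, non-separating curves in $S$. Then
\[
  j(Y[x,y])=i(x,y)\,j(Y)
\]
for every choice of the gluing maps and of the cycle in the block.
\end{theorem}

\begin{proof}
Put $d=j(Y)$ and $n=i(x,y)$, and place the curves in minimal position. For $n\le1$ the result is \eqref{eq:base}. For $n\ge2$, orient the curves and consider the signs of the intersection points in their order along $y$.

\emph{The alternating case.} Suppose that the signs alternate. Then each arc of $y\setminus x$ has both ends on the same side of $x$. So each boundary circle of a regular neighborhood of $x\cup y$ runs along only one side of $x$. Some component of $S\setminus(x\cup y)$ is adjacent to both sides of $x$. Otherwise we could label each component by its side; components adjacent across $y$ would have the same label, and $x$ would separate. Such a component has at least two boundary circles. Since $x\cup y$ is connected, a curve $c$ parallel to one of these circles is non-separating. Lemma~\ref{lem:nonfilling} proves the theorem in this case.

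\emph{Splitting the curve.} In the remaining case, two consecutive points have the same sign. Shrink the arc of $y$ between them to a point $p$. Then $x$ becomes a union of two simple closed curves $x_1$ and $x_2$, which meet only at $p$. The three curves $x_1$, $x_2$, $y$ are pairwise transverse there. If $n_k=|x_k\cap y|$, then $n_k\ge1$ and $n_1+n_2=n$. We recover $x$ by resolving the crossing of $x_1$ and $x_2$, so
\[
  x=D_{x_1}^{\epsilon}x_2
\]
for a sign $\epsilon$. It follows that $n\le i(x_1,y)+i(x_2,y)$, and hence $i(x_k,y)=n_k$.

\emph{The upper bound.} The curves $x$, $x_1$, $x_2$ form a triangle. So Lemma~\ref{lem:triangle} and induction on $n$ give $f^+(x,y)\le nd$. Combining this with \eqref{eq:parallel}, we have the following statement for every capped $Y$:
\begin{equation}\label{eq:upper}
  f^+(x,y)\le m\,j(Y)\quad\text{whenever $x$ and $y$ meet transversely in $m\ge1$ points.}
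\end{equation}
(If the two curves are isotopic, then $m$ is even.)

\emph{The lower bound.} We use a second induction on $n$, for all capped manifolds at once. Only the case in which the signs do not alternate remains. If $n=2$, a neighborhood of $x\cup y$ is a two-holed torus. Its complement contains a non-separating curve, and Lemma~\ref{lem:nonfilling} applies. So assume that $n\ge3$.

We claim that $x_3=D_y^\epsilon x_2$ can be drawn so as to meet $x_1$ in $n_1n_2-1$ points. The curve $x_3$ is obtained from $x_2$ and $n_2$ parallel copies of $y$ by resolving the crossings, and in this form it meets $x_1$ in $n_1n_2+1$ points. Take coordinates at $p$ with $x_1$ horizontal and $x_2$ vertical, oriented so that $D^\epsilon$ turns to the left. Then $x$ runs through the first and third quadrants. So does $y$, because it meets $x$ twice near $p$. Move the copies of $y$ slightly downward. The strand of $x_3$ that comes down the vertical axis now crosses $x_1$ at $p$, turns left onto the nearest copy of $y$, and at once crosses $x_1$ again. Removing this bigon proves the claim. Since $n\ge3$, we have $n_1n_2-1\ge1$.

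In the part $H_{x_2}$ of the block $B(x_2,y)$, place a copy of $y$ and, at a lower level, a copy of $x_1$. Use the triad $(0,\epsilon,\infty)$ on the first and $(\infty,0,\epsilon)$ on the second. By \eqref{eq:surgery}, five of the fillings contain the following stacks of blocks, listed from the bottom up.
\[
\begin{array}{ll}
  Y_{00}: & B(y,y),\ B(x_2,y)\\
  Y_{01}: & B(x_1,y),\ B(y,x_1),\ B(x_2,y)\\
  Y_{10}: & B(x_3,y)\\
  Y_{11}: & B(x_1,y),\ B(x_3,x_1)\\
  Y_{22}: & B(x,y)
\end{array}
\]
We arrange that $Y_{22}$ is the given manifold $Y[x,y]$, with its given cycle. The block $B(y,y)$ in $Y_{00}$ contains a sphere, which a meridian of the first knot meets once. Adding that meridian to the cycle does not change its homology class in $Y_{22}$. So we may assume that the cycle is odd on the sphere. Then $Y_{00}$ has no twisted representations, and $J(Y_{00})=0$.

Insert the blocks one at a time, noting that $i(x_3,y)=n_2$. The inductive hypothesis and \eqref{eq:upper} give
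\[
  j(Y_{01})=n_1^2n_2\,d,\qquad j(Y_{10})=n_2\,d,\qquad j(Y_{11})\le(n_1n_2-1)\,n_1\,d .
\]
By Lemma~\ref{lem:two-knots},
\[
  j(Y_{22})\ \ge\ \bigl(n_1^2n_2+n_2-(n_1n_2-1)n_1\bigr)d\ =\ nd. \qedhere
\]
\end{proof}

To apply the theorem we need a non-zero value of $j(Y)$.

\begin{lemma}\label{lem:nonzero}
For any $R$ of genus at least $2$, and for either parity of $\omega\cdot R$, there is a capped manifold with $j(Y)>0$.
\end{lemma}

\begin{proof}
Let $Y$ be the double of $C(R,c)$, with $c$ non-separating. Cutting along four incompressible tori divides $Y$ into $(R\setminus c)\times S^1$, $(T\setminus c')\times S^1$, and the product of a four-holed sphere with a circle. So $Y$ is irreducible. An incompressible surface homologous to $\hat R$ can be made to meet the tori in essential curves. Its parts in the first two pieces project with degree one to $R\setminus c$ and $T\setminus c'$, so its Euler characteristic is at most $\chi(\hat R)$. Thus $\hat R$ has minimal genus. Let $\omega$ be a circle factor in the first piece if $\omega\cdot R$ is to be odd, and in the second piece otherwise. In both cases $\omega\cdot\hat R$ is odd, and $J(Y)\ne0$ by \cite[Theorem~7.21]{KM-sutures}.
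\end{proof}

\section{Volume growth}\label{sec:volume}

\subsection{An upper bound for instanton homology}

Let $P$ be a compact, connected, oriented surface with $b\ge1$ boundary circles. For $\mathbf t\in[-2,2]^b$, let $\X(P,\mathbf t)$ be the space of conjugacy classes of representations $\pi_1P\to\SU(2)$ with boundary traces $\mathbf t$. Let $\psi$ be a diffeomorphism of $P$ that is the identity near the boundary. If $P$ is embedded in a closed $3$-manifold $Y$, we write $Y_n$ for the result of cutting along $P$ and regluing by $\psi^n$.

\begin{proposition}\label{prop:volume}
Suppose that $\omega\subset Y\setminus P$ has odd intersection with a closed oriented surface in $Y\setminus P$. Suppose also that every twisted representation of $Y\setminus P$ has traces $\mathbf t$ on the boundary circles of a parallel copy of $P$. Then
\[
  \limsup_{n\to\infty}\tfrac1n\log\dim I_*(Y_n)_\omega\ \le\ h(\psi,\X(P,\mathbf t)).
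\]
\end{proposition}

\begin{proof}
Write $h$ for the right-hand side, and fix $\eta>0$.

\emph{A Heegaard splitting.} Let $V_0=P\times[-1,1]$ be a thin neighborhood of $P$. Attach $1$-handles to $V_0$, disjoint from $\omega$ and with feet in $\partial P\times[-1,1]$, so as to obtain a handlebody $V$ whose complement $U$ is also a handlebody. Their common boundary $\Gamma$ contains the copy $P\times\{1\}$ of $P$. Extend $\psi$ by the identity to a diffeomorphism $\Psi$ of $\Gamma$. Then $Y_n$ is the union of $U$ and $V$, glued by $\Psi^n$.

Let $L\subset\X(\Gamma)$ be the set of restrictions of twisted representations of $U$. Let $L'$ be the set of restrictions of representations of $V$, and put $L'_n=\Psi^n(L')$. In the smooth symplectic manifold $\X^*(\Gamma)$ of irreducible classes, these are submanifolds of half the dimension.

Let $K\subset L$ be the compact set of classes that are trivial on the belt circles of the $1$-handles. Its elements are restrictions of twisted representations of $Y\setminus V_0$, so they have traces $\mathbf t$ on $\partial P$. They are also irreducible. Indeed, the surface on which $\omega$ is odd expresses $-1$ as a product of commutators in the image, and $\pi_1\Gamma$ maps onto $\pi_1(Y\setminus V_0)$. The belt circles are fixed by $\Psi$, so every element of every $L'_n$ is trivial on them.

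\emph{Perturbations.} By Goldman and Xia \cite{GX}, there are simple closed curves $\gamma_1,\dots,\gamma_k$ on $\Gamma$ whose trace functions have differentials spanning the cotangent space at every point of $\X^*(\Gamma)$. Their Hamiltonian flows extend continuously to $\X(\Gamma)$. For $\tau\in\mathbb R^k$, let $\Theta_\tau$ be the composite of these flows for times $\tau_1,\dots,\tau_k$.

Fix $\delta>0$, to be specified below. Choose a neighborhood $L_0$ of $K$ in $L$ with compact closure in $\X^*(\Gamma)$, and then a closed cube $Q\subset\mathbb R^k$ centered at $0$. If these are small enough, then the following hold.
\begin{enumerate}
\item[(a)] The map $\Theta(\tau,\ell)=\Theta_\tau(\ell)$ is a submersion to $\X^*(\Gamma)$ on a neighborhood of $Q\times\overline{L}_0$.
\item[(b)] On $\Theta(Q\times L_0)$, the traces on $\partial P$ are within $\delta$ of $\mathbf t$.
\item[(c)] If $\tau\in Q$ and $\ell\in L$, and $\Theta_\tau(\ell)$ is trivial on the belt circles, then $\ell\in L_0$.
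\end{enumerate}
The last condition follows from compactness of $L$. The choices do not depend on $n$.

Place the $\gamma_i$ on distinct parallel copies of $\Gamma$ in $Y_n$. Perturb the Chern--Simons functional by the traces of the holonomy along these curves, with coefficients proportional to the $\tau_i$. Such a perturbation acts on flat connections on $\Gamma$ by the Hamiltonian flows above. The critical points correspond to the points of $\Theta_\tau(L)\cap L'_n$, and an irreducible intersection point gives a non-degenerate critical point exactly when it is transverse \cite{Herald,HK}. By (a) and (c), all the intersection points lie in $\Theta_\tau(L_0)$ and are irreducible, for every $\tau\in Q$. Since no reducible critical points occur in this connected family, each of its non-degenerate members can be used to compute the Floer homology \cite{BD,KM-knots}. By (a) and Sard's theorem we conclude that, for almost every $\tau\in Q$,
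\[
  \dim I_*(Y_n)_\omega\ \le\ \#\bigl(\Theta_\tau(L_0)\cap L'_n\bigr).
\]

\emph{Integration.} We average over $\tau$, as in \cite{CGG}. The preimage of $L'_n$ in $Q\times L_0$ is a $k$-dimensional manifold. Projection to $Q$ does not increase volume, so the integral over $Q$ of the right-hand side above is at most the volume of this preimage. By (a), the map $\Theta$ is a coordinate projection in each of finitely many charts. So that volume is at most a constant times the volume of $L'_n\cap\Theta(Q\times L_0)$. Therefore
\begin{equation}\label{eq:crofton}
  \dim I_*(Y_n)_\omega\ \le\ C_1\vol\bigl(L'_n\cap\Theta(Q\times L_0)\bigr),
\end{equation}
with $C_1$ independent of $n$.

\emph{Yomdin's theorem.} To estimate this volume we pass to a smooth compact manifold. Choose a base point on each circle of $\partial P$. Let $\cH_P$ be the space of flat $\SU(2)$ connections on $P$, modulo gauge transformations that are trivial at the base points. Define $\cH_{P'}$ in the same way for the complementary surface $P'\subset\Gamma$. Both are products of copies of $\SU(2)$. The map $\Psi$ acts smoothly on $\cH=\cH_P\times\cH_{P'}$, and trivially on the second factor. The space $\X(\Gamma)$ is the quotient by $\SU(2)^b$ of the subset of $\cH$ where the boundary holonomies match. The preimage $\Lambda$ of $L'$ is a compact smooth submanifold, namely the space of flat connections on $V$ trivialized at the base points.

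Let $\cH_\delta\subset\cH$ be the compact invariant set where the traces on $\partial P$ differ from $\mathbf t$ by at most $\delta$. The quotient map is a principal bundle over $\X^*(\Gamma)$, so over a compact subset the volumes upstairs and downstairs are comparable. By (b) and \eqref{eq:crofton},
\begin{equation}\label{eq:upstairs}
  \dim I_*(Y_n)_\omega\ \le\ C_2\vol\Psi^n(\Lambda\cap\cH_\delta).
\end{equation}

By (E1), the entropy of $\Psi$ on $\cH_0$ is at most $h$. Take $\varepsilon$ as in (E2) for $\Psi$, $\Lambda$ and $\eta$. For some $N$ we can cover $\cH_0$ by at most $e^{N(h+\eta)}$ open sets $B(z,N,\varepsilon/2)$. None of this depends on $\delta$, and we now choose $\delta$ so that these sets cover $\cH_\delta$. Since $\cH_\delta$ is invariant, each of its points lies in one of the sets at each of the times $0,N,2N,\dots$. It follows that $\cH_\delta$ is covered by at most $C_3e^{n(h+\eta)}$ sets $B(z,n,\varepsilon)$. By (E2) and \eqref{eq:upstairs},
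\[
  \dim I_*(Y_n)_\omega\le C_4\,e^{n(h+2\eta)} .
\]
As $\eta$ was arbitrary, the proposition follows.
\end{proof}

\subsection{Proof of the main theorem}

We may assume that $\lambda(\phi)>1$. In genus at least $3$ we prove a little more than was stated. Let $P$ be the complement of an open disk in $S$. Then $\X(P,2)=\X(S)$, while $\X(P,-2)$ is the twisted character variety.

\begin{theorem}\label{thm:both}
Suppose that $g\ge3$, and let $\psi$ be a representative of $\phi$ supported in the interior of $P$. Then $h(\psi,\X(P,\pm2))\ge\log\lambda(\phi)$ for both signs.
\end{theorem}

\begin{proof}
Take a capped manifold $Y$ as in Lemma~\ref{lem:nonzero}, with $R$ of genus $g-1$ and with $\omega\cdot R$ even or odd according as the sign is $+$ or $-$. Non-separating curves fill $S$, so we can choose a non-separating curve $y$ as in (E3). Regard $P$ as lying in the middle level $S$ of the block in $Y[y,y]$, and arrange that the cycle meets this level only in the complementary disk. That disk shows that every twisted representation of the complement of $P$ sends $\partial P$ to $(-1)^{\omega\cdot R}$. The surface $F$ is disjoint from $P$, so Proposition~\ref{prop:volume} applies.

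Regluing by $\psi^n$ produces a manifold of the form $Y[\phi^{\pm n}y,y]$, the sign depending on conventions. By Theorem~\ref{thm:rank}, its instanton homology has dimension at least $i(\phi^ny,y)$. Now use (E3).
\end{proof}

This proves Theorem~\ref{thm:main} for $g\ge3$. In genus $2$ the surface $S_x$ is a torus, and Lemma~\ref{lem:compress} is not available. We pass instead to the quotient by the hyperelliptic involution.

\begin{proof}[Proof of Theorem~\ref{thm:main} for $g=2$]
Both sides of the inequality are multiplied by $k$ when $\phi$ is replaced by $\phi^k$. By the Birman--Hilden theorem \cite{BH}, we may therefore assume that $\phi$ is the lift of a diffeomorphism $\psi$ of the six-holed sphere $P$ that is the identity near the boundary. We have $\lambda(\psi)=\lambda(\phi)$. Curves that enclose two holes fill $P$, so we can choose such a curve $y$ as in (E3).

Glue to $P$ a connected surface of genus $3$ with six boundary circles, obtaining a closed surface $S'$. Then $y$ is non-separating in $S'$, and $S'\setminus P$ contains a subsurface $E$ of genus $3$ with connected boundary. Let $R=S'_y$ and $Y=S^1\times R$. Each side of $y$ in $P$ contains an even number of holes, so there is a cycle $\gamma\subset R$ that crosses each of the six circles $\partial_kP$ once. Let $\omega$ be the union of a copy of $\gamma$ and a circle $S^1\times\{q\}$ with $q\in E$. With $F=R$, this is a marked manifold and $j(Y)>0$.

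Form $Y[y,y]$ using the identity as the gluing map, with $\gamma$ outside the block, and regard $P$ as lying in the middle level of the block. Push the circles $\partial_kP$ slightly out of $P$. They sweep out six tori disjoint from $P$, each meeting $\omega$ once. A twisted representation sends the two generators of such a torus to anticommuting elements of $\SU(2)$, and these have trace zero. So Proposition~\ref{prop:volume} applies with $\mathbf t=\mathbf 0$. By Corollary~\ref{cor:stable}, the instanton homology of the $n$-th reglued manifold has dimension at least $i(\psi^ny,y)$. Hence
\[
  h(\psi,\X(P,\mathbf 0))\ge\log\lambda(\phi).
\]

It remains to use the well-known map from $\X(P,\mathbf 0)$ to $\X(S)$ (compare \cite{Kirk}). Let $\chi:\pi_1P\to U(1)$ send three boundary loops to $\sqrt{-1}$ and the other three to $-\sqrt{-1}$. If $\rho$ has trace zero on the boundary loops, then $\chi\rho$ sends each of them to an element of order two. Its determinant $\chi^2$ is the character that defines the hyperelliptic cover. So the restriction of $\chi\rho$ to the double cover extends to a representation $\pi_1S\to\SU(2)$. This defines a continuous map $\X(P,\mathbf 0)\to\X(S)$, which is equivariant because $\psi$ preserves $\chi$. Its fibers are finite, because $\chi\rho$ is a summand of the representation induced from its restriction. The result follows from (E1).
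\end{proof}

\section{Applications}\label{sec:applications}

\subsection{Other compact groups}

\begin{proof}[Proof of Corollary~\ref{cor:G}]
Lift $\phi$ to an automorphism of $\pi_1S$. By (E1), and because entropy does not increase on passing to a quotient, its entropy on $\Hom(\pi_1S,G)$ equals $h(\phi,\X(S,G))$. There is a homomorphism $\SU(2)\to G$ with finite kernel. It induces an equivariant map $\Hom(\pi_1S,\SU(2))\to\Hom(\pi_1S,G)$ with finite fibers. The lower bound follows from (E1) and Theorem~\ref{thm:main}.

For the upper bound, let $\ell_n$ be the greatest word length of the image of a standard generator under $\phi^n$. The exponential growth rate of $\ell_n$ is at most $\log\lambda(\phi)$ \cite[Expos\'e~10]{FLP}. On $\Hom(\pi_1S,G)\subset G^{2g}$, the map $\phi^n$ is $\ell_n$-Lipschitz for the maximum of bi-invariant metrics on the factors. Its entropy is therefore at most $2g(\dim G)\log\ell_n$. Divide by $n$ and let $n\to\infty$.
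\end{proof}

\subsection{Invariant measures}

Theorem~\ref{thm:main} says most when the homological bounds say nothing. In that case the entropy comes entirely from representations with dense image.

\begin{corollary}
Let $\phi$ be pseudo-Anosov, and suppose that for each connected double cover of $S$, some power of $\phi$ has a lift acting trivially on first homology. Then there is an ergodic $\phi$-invariant probability measure on $\X(S)$ of positive entropy for which almost every representation has dense image in $\SU(2)$.
\end{corollary}

\begin{proof}
Theorem~\ref{thm:main} and the variational principle provide an ergodic measure of positive entropy. Such a measure gives no mass to the periodic points. A representation whose image is not dense either has image in a binary tetrahedral, octahedral or icosahedral group, or is conjugate into the normalizer of a circle. There are finitely many classes of the first kind. A class of the second kind is determined, up to finite ambiguity, by a character of the first homology of a double cover. So all of these classes are periodic.
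\end{proof}

On the twisted character variety we obtain a quantitative statement about derivatives.

\begin{corollary}
In the situation of Theorem~\ref{thm:both}, there is an ergodic invariant probability measure on $\X(P,-2)$ whose top Lyapunov exponent is at least $(3g-3)^{-1}\log\lambda(\phi)$.
\end{corollary}

\begin{proof}
The map is a $C^\infty$ symplectomorphism of a closed manifold of dimension $6g-6$. It has an ergodic measure of maximal entropy \cite{Newhouse}. At most $3g-3$ of the exponents of this measure are positive, and their sum is at least the entropy by Ruelle's inequality \cite{Ruelle}.
\end{proof}

\begin{remark}
These measures need not be absolutely continuous. Our argument does not decide whether a pseudo-Anosov class has positive entropy with respect to the symplectic volume, and it does not determine the exact value of the topological entropy.
\end{remark}

\end{document}
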